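\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[hmargin=3cm,vmargin=2.5cm,includehead,includefoot]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Nz}{\mathbb N}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\Spec}{{\rm Spec\,}}
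\newcommand{\dist}{{\rm dist}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\spkl}[1]{\langle #1 \rangle}

\title[Cartan subalgebras. Pure infiniteness and Lie groups]{Cartan subalgebras in C*-algebras. \\ Pure infiniteness and Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a separable purely infinite simple C*-algebra has a Cartan subalgebra if and only if it is the reduced C*-algebra of a twisted Hausdorff \'etale groupoid. Nothing is assumed about isotropy, nuclearity or exactness. In particular, the reduced C*-algebra of a non-abelian free group, which has no Cartan subalgebra, acquires one after tensoring with $\cO_\infty$. The main tool is a non-nuclear counterpart of Kirchberg's absorption theorem: every separable unital purely infinite simple C*-algebra is isomorphic to its reduced free product with $\cO_\infty$. We also take up a question of Li and Renault about connected Lie groups. Cartan subalgebras exist in the reduced C*-algebras of all linear semisimple groups, but they never exist for solvable groups of exponential growth, and they can fail to exist for nilpotent groups.
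\end{abstract}

\maketitle

\setlength{\parindent}{0cm} \setlength{\parskip}{0.25cm}

\section{Introduction}

The question whether a C*-algebra $A$ comes from a groupoid can be asked in a weak and in a strong form. In the weak form, one asks for a \emph{groupoid model}, by which we mean an isomorphism $A \cong C^*_r(G,\Sigma)$, where $\Sigma$ is a twist over a locally compact Hausdorff \'etale groupoid $G$. In the strong form, one asks for a \emph{Cartan subalgebra}. This is a maximal abelian subalgebra $D \subseteq A$ which contains an approximate unit for $A$, is the range of a faithful conditional expectation, and whose normalizers generate $A$. Here $n \in A$ is a normalizer if $nDn^* \cup n^*Dn \subseteq D$. By the work of Kumjian and Renault \cite{Kum86,R08}, a separable C*-algebra has a Cartan subalgebra exactly when it has a groupoid model with $G$ topologically principal.

Li and Renault \cite{LR} showed that the two forms are different: for $r \geq 2$, the algebra $C^*_r(\Fz_r)$ is simple and has an obvious groupoid model, but it has no Cartan subalgebra. Their proof goes through the II$_1$ factor $L\Fz_r$, and they asked for a C*-algebraic one. They also found Cartan subalgebras for several connected Lie groups, asked for a conceptual explanation, and raised the existence problem for classifiable C*-algebras.

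Progress since then has mostly concerned nuclear C*-algebras. A separable nuclear C*-algebra with a Cartan subalgebra satisfies the UCT \cite{BL}, and every classifiable C*-algebra satisfying the UCT has a Cartan subalgebra \cite{Li}; see \cite{ES,IR} for recent refinements. For groupoids which are not topologically principal, the known general method is to enlarge $C_0(G^{(0)})$ by an abelian normal subgroupoid of the isotropy \cite{BNRSW,DGNRW,ADHMNY}. This gives nothing when the isotropy comes from a free group.

Our main result, Theorem~\ref{THM:Cartan}, says that \emph{for separable purely infinite simple C*-algebras, the weak and the strong form of the existence question are equivalent}. The isotropy groups may be arbitrary, and the algebra need not be nuclear, exact or $\cZ$-stable. For instance, $C^*_r(\Gamma) \otimes \cO_\infty$ has a Cartan subalgebra for every countable C*-simple group $\Gamma$.

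This is in contrast with the situation for von Neumann algebras, where Ozawa and Popa \cite{OP} proved that the tensor product of $L\Fz_r$ with a II$_1$ factor never has a Cartan subalgebra. It also restricts the possible answers to the question of Li and Renault about $C^*_r(\Fz_r)$. Any proof that this algebra has no Cartan subalgebra must use a property, such as the existence of a trace, which is lost on tensoring with $\cO_\infty$. The paper is organized as follows.

Section~2 contains the main tool, Theorem~\ref{THM:abs}. It implies that every separable unital purely infinite simple C*-algebra $A$ is isomorphic to its reduced free product with $\cO_\infty$, taken with respect to any state on $A$ and the vacuum state on $\cO_\infty$. For nuclear $A$, this follows from results of Pimsner and Kumjian \cite{Pim,Kum04} and the Kirchberg--Phillips theorem. For general $A$, the closest results we know of concern selflessness \cite{Rob,Oza,Gou}, which provides embeddings of free products into an ultrapower of $A$ rather than isomorphisms with $A$. We follow the outline of the proof of Kirchberg's $\cO_\infty$-absorption theorem \cite[Chapter~7]{Ror}. The new step is a replacement for the uniqueness theorem of Lin and Phillips \cite{LP}, in which the unitaries are required to almost commute with $A$.

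In Section~3 we prove the main result. Taking a free product with $\cO_\infty$ has the effect of attaching a tree to the unit space of a given groupoid model. The isotropy moves the branches of this tree, so the new model is topologically principal. By Section~2, the C*-algebra has not changed.

Sections~4 and 5 deal with connected Lie groups and are independent of the rest. In Section~4 we deduce from Wassermann's structure theorem \cite{Was} that the reduced C*-algebra of every connected linear semisimple Lie group has a Cartan subalgebra; \cite{LR} treats real rank one and complex groups. In Section~5 we show that this does not extend to connected Lie groups in general. An index obstruction rules out Cartan subalgebras, and even groupoid models, for every connected solvable Lie group of exponential growth, beginning with the $ax+b$ group. A variant of it rules out Cartan subalgebras for a five-dimensional nilpotent group.

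Several things are left open. We do not settle the stably finite analogue of the main result (Question~\ref{Q:Z}), and we do not determine which groups of polynomial growth have Cartan subalgebras. Since Theorem~\ref{THM:Cartan} starts from a groupoid model, it gives no new information on the UCT problem.

\section{An absorption theorem for purely infinite simple C*-algebras}

Inner products are linear in the second variable, and $\theta_{\xi,\eta}$ is the rank one operator $\zeta \mapsto \spkl{\eta,\zeta}\xi$. Let $A \subseteq B$ be a unital inclusion of C*-algebras and $\pi$ a unital representation of $A$ on a separable Hilbert space $H$. A \emph{$\pi$-family} in $B$ is a linear map $H \to B$, $\xi \mapsto S_\xi$, such that
$$
  a S_\xi = S_{\pi(a)\xi} \quad \text{and} \quad S_\xi^* S_\eta = \spkl{\xi,\eta} 1 \qquad (a \in A, \ \xi, \eta \in H).
$$
In the language of \cite{Pim}, this is a Toeplitz representation of the correspondence $H \otimes A$. We will show that adjoining a $\pi$-family to a purely infinite simple C*-algebra does not change its isomorphism class.

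\subsection{A path of unitaries in the CAR algebra}

Write $M^{(n)} = M_2^{\otimes n}$ and $M^{(0)} = \Cz$, and embed $M^{(n)}$ into $M^{(n+1)}$ by $x \mapsto x \otimes 1$. For $y \in M_2$ and $x \in M^{(n)}$, we then have $y \otimes x \in M^{(n+1)}$, and $x \mapsto 1 \otimes x$ is the one-sided shift. Put
$$
  R = \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}.
$$
The idea of using anticommuting generators to produce almost invariant elements for the shift comes from \cite{BKRS}.

\begin{lemma}
\label{LEM:path}
For every $\ve > 0$ there are an integer $N \geq 1$ and a continuous path of unitaries $U(s) \in M^{(\lceil s \rceil)}$, $0 \leq s \leq N$, such that $U(0) = 1$ and
$$
  \norm{U(\min(s+1,N)) - R \otimes U(s)} \leq \ve \qquad (0 \leq s \leq N).
$$
\end{lemma}
\begin{proof}
Let $\sigma_1, \sigma_2, \sigma_3$ be the Pauli matrices. For $t \in [0,1]$, put $z_t = \cos(\frac{\pi t}{2}) \sigma_3 + \sin(\frac{\pi t}{2}) \sigma_1$ and $R_t = z_t z_0$, so that $R_0 = 1$ and $R_1 = R$. Since $z_t$ anticommutes with $\sigma_2$, the self-adjoint unitaries $c_{t,j} = z_t^{\otimes (j-1)} \otimes \sigma_2$, $j \geq 1$, anticommute pairwise. Moreover, $z_t \otimes c_{t,j} = c_{t,j+1}$. Hence $c_t = k^{-1/2} \sum_{j=1}^k c_{t,j}$ is a self-adjoint unitary in $M^{(k)}$ with $\norm{z_t \otimes c_t - c_t} = \sqrt{2/k}$. Fix $k$ such that $\delta = 2\sqrt{2/k} < \min(1,\ve/2)$. The unitaries $w_t = c_t c_0 \in M^{(k)}$ depend continuously on $t$ and satisfy
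$$
  w_0 = 1, \qquad \norm{R_t \otimes w_t - w_t} \leq \delta.
$$

For an integer $n \geq 0$ and $s \in [n,n+1]$, put $R_t^{[s]} = R_t^{\otimes n} \otimes R_{t(s-n)} \in M^{(\lceil s \rceil)}$. This is continuous in $(t,s)$, and $R_t^{[s+1]} = R_t \otimes R_t^{[s]}$. So the path $R_1^{[s]}$ satisfies the desired recursion exactly, while the constant path $w_1$ satisfies it up to $\delta$. We pass slowly from the first to the second.

The unitary $y_t = (R_t \otimes w_t)^* w_t \in M^{(k+1)}$ is within $\delta$ of $1$. So are its powers $y_t^{\alpha}$, $0 \leq \alpha \leq 1$, taken with the principal branch. Define
$$
  d(t,s) = y_t^{s-k} \, w_t^* \, R_t^{[s]} \qquad (k \leq s \leq k+1).
$$
Then $d(t,k+1) = (R_t \otimes w_t)^* (R_t \otimes R_t^{[k]}) = 1 \otimes d(t,k)$. Therefore the rule $d(t,s+1) = 1 \otimes d(t,s)$ extends $d$ continuously to all $s \geq k$. We have $d(t,s) \in M^{(\lceil s \rceil)}$ and $d(0,s) = 1$. As the shift is isometric, there is an integer $L \geq 1$ such that $\norm{d(t,s) - d(t',s)} \leq \ve/2$ for all $s \geq k$ whenever $|t - t'| \leq 1/L$.

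Let $N = k+1+L$. Let $t(s)$ be the function which equals $1$ for $s \leq k+1$, equals $0$ for $s \geq N$, and is linear in between. Set
$$
  U(s) = R_1^{[s]} \quad (0 \leq s \leq k), \qquad U(s) = w_1 \, d(t(s),s) \quad (s \geq k).
$$
The two formulas agree at $s = k$. For $s \leq k-1$ we have $U(s+1) = R \otimes U(s)$. For $k-1 \leq s \leq k$, the unitary $U(s+1) = w_1 y_1^{s+1-k} w_1^* (R \otimes U(s))$ is within $\delta$ of $R \otimes U(s)$. For $s \geq k$, the unitaries
$$
  U(s+1) = w_1 \big(1 \otimes d(t(s+1),s)\big) \quad \text{and} \quad R \otimes U(s) = (R \otimes w_1)\big(1 \otimes d(t(s),s)\big)
$$
differ by at most $\delta + \ve/2$. Finally, $U(s) = w_1$ for $s \geq N$, so $U(s+1) = U(\min(s+1,N))$.
\end{proof}

\subsection{Orthogonal families are approximately conjugate}

In the next result, $A$ is an arbitrary unital C*-algebra. It is easy to find a unitary $u$ which almost commutes with $A$ and satisfies $u S^1_\xi \approx S^2_\xi$: one cuts off a rotation with a quasicentral approximate unit, in the spirit of \cite{Arv,KOS}. What we need is $u S^1_\xi \approx S^2_\xi u$, and this recursion is what Lemma~\ref{LEM:path} solves.

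\begin{proposition}
\label{PROP:conj}
Let $A \subseteq C$ be a unital inclusion, and let $S^1$ and $S^2$ be $\pi$-families in $C$ with $(S^1_\xi)^* S^2_\eta = 0$ for all $\xi, \eta \in H$. Let $F \subseteq A$ be a finite set of contractions, $H_0 \subseteq H$ a finite dimensional subspace and $\ve > 0$. Then there is a unitary $u \in C$ such that
$$
  \norm{ua - au} \leq \ve \quad (a \in F), \qquad \norm{u S^1_\xi u^* - S^2_\xi} \leq \ve \norm{\xi} \quad (\xi \in H_0).
$$
\end{proposition}
\begin{proof}
The formula $\Lambda(\theta_{\xi,\eta} \otimes e_{jl} \otimes c) = S^j_\xi \, c \, (S^l_\eta)^*$ defines a $*$-homomorphism
$$
  \Lambda: \: \cK(H) \otimes M_2 \otimes C \to C.
$$
For $a \in A$, it satisfies
\begin{equation}
\label{Lambda}
  a \Lambda(x) = \Lambda((\pi(a) \otimes 1 \otimes 1) x), \qquad \Lambda(x) a = \Lambda(x (\pi(a) \otimes 1 \otimes 1)).
\end{equation}

Apply Lemma~\ref{LEM:path} with $\ve/2$ to obtain $N$ and $U$. Then $U$ is a unitary in the C*-algebra
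$$
  \cC = \{ f \in C([0,N], M^{(N)}) : f(s) \in M^{(\lceil s \rceil)} \text{ for all } s \}.
$$
For $\tau \in [0,1]$, define $g_\tau: \: [0,N] \to [0,N]$ by $g_\tau(s) = \tau \min(s+1,N)$. Since $g_\tau(s) \leq s+1$, we have $f(g_\tau(s)) \in M_2 \otimes M^{(\lceil s \rceil)}$ for $f \in \cC$. Thus $f \mapsto f \circ g_\tau$ is a unital $*$-homomorphism $\cC \to M_2 \otimes \cC$. We have
$$
  U \circ g_0 = 1, \qquad \norm{U \circ g_1 - R \otimes U} \leq \ve/2.
$$
The map $\tau \mapsto U \circ g_\tau - 1$ is continuous and vanishes at $0$. So there are $f_1, \dotsc, f_q \in M_2 \otimes \cC$ with
\begin{equation}
\label{poly}
  \Big\| U \circ g_\tau - 1 - \sum_{j=1}^q \tau^j f_j \Big\| \leq \ve/4 \qquad (0 \leq \tau \leq 1).
\end{equation}
Choose $\delta > 0$ with $\delta \sum_j j \norm{f_j} \leq \ve/2$. By \cite{Arv}, some convex combination $h$ of finite rank projections whose ranges contain $H_0$ satisfies $\norm{h \pi(a) - \pi(a) h} \leq \delta$ for all $a \in F$. Write $h = \sum_{i=1}^m \tau_i p_i$, where the $p_i$ are mutually orthogonal rank one projections and $0 < \tau_i \leq 1$. Let $p = \sum_i p_i$.

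For $f \in \cC$, the value $f(0)$ is a scalar. We define unital $*$-homomorphisms $\Phi_n: \: \cC \to C$ by $\Phi_0(f) = f(0) 1$ and
$$
  \Phi_{n+1}(f) = f(0) \big(1 - \Lambda(p \otimes 1 \otimes 1)\big) + \sum_{i=1}^m \Lambda\big( p_i \otimes (\id_{M_2} \otimes \Phi_n)(f \circ g_{\tau_i}) \big).
$$

We claim that $\norm{\Phi_{n+1}(U) - \Phi_n(U)} \to 0$. The summands above lie in mutually orthogonal corners. Applying the recursion $n$ times therefore gives
$$
  \norm{\Phi_{n+1}(U) - \Phi_n(U)} \leq \max_g \norm{(\id_{M^{(n)}} \otimes \Phi_1 - \id_{M^{(n)}} \otimes \Phi_0)(U \circ g)},
$$
where $g$ runs through the compositions of $n$ of the maps $g_{\tau_i}$, and $U \circ g$ is viewed in $M^{(n)} \otimes \cC$. For $n \geq N$, the constant function with value $U(g(0))$ lies in $M^{(n)} \otimes 1$, where the two homomorphisms agree. Hence the right hand side is at most
$$
  2 \max_g \sup_s \norm{U(g(s)) - U(g(0))}.
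$$
Let $\tau_*$ be the largest of the $\tau_i$ which are smaller than $1$, and $\tau_* = 0$ if there is none. The map $g_\tau$ is $\tau$-Lipschitz, and the $N$-fold composition of $g_1$ is constant. So any composition of $N$ of the maps $g_{\tau_i}$ is $\tau_*$-Lipschitz, and the image of $g$ has diameter at most $N \tau_*^{\lfloor n/N \rfloor}$. The claim follows because $U$ is uniformly continuous.

Fix $n$ with $\norm{\Phi_{n+1}(U) - \Phi_n(U)} \leq \ve/2$. Put $u = \Phi_{n+1}(U)$ and $v(\tau) = (\id \otimes \Phi_n)(U \circ g_\tau) \in M_2 \otimes C$. Then
\begin{equation}
\label{u}
  u = 1 + \sum_{i=1}^m \Lambda\big(p_i \otimes (v(\tau_i) - 1)\big).
\end{equation}
By \eqref{poly}, $u$ is within $\ve/4$ of $1 + \sum_j \Lambda(h^j \otimes (\id \otimes \Phi_n)(f_j))$. Using \eqref{Lambda}, we obtain
$$
  \norm{ua - au} \leq \ve/2 + \delta \sum_j j \norm{f_j} \leq \ve \qquad (a \in F).
$$
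Now let $\xi \in H_0$. As $h \xi = \xi$, we have $p \xi = \xi$, and $p_i \xi = 0$ unless $\tau_i = 1$. So \eqref{u} gives
$$
  u S^1_\xi = S^1_\xi \, v(1)_{11} + S^2_\xi \, v(1)_{21}.
$$
We know that $\norm{v(1) - R \otimes \Phi_n(U)} \leq \ve/2$, and hence $\norm{v(1) - R \otimes u} \leq \ve$. The first column of $R \otimes u$ has the entries $0$ and $u$, and the row $(S^1_\xi, S^2_\xi)$ has norm $\norm{\xi}$. Therefore $\norm{u S^1_\xi - S^2_\xi u} \leq \ve \norm{\xi}$.
\end{proof}

\subsection{The absorption theorem}

We write $B_\infty = \ell^\infty(\Nz,B) / c_0(\Nz,B)$, and we view $A_\infty$ and $B$ as subalgebras of $B_\infty$.

\begin{lemma}
\label{LEM:exist}
Let $A \subseteq B$ be a unital inclusion, where $A$ is separable, purely infinite and simple. For every $\pi$-family $S$ in $B$, there is a $\pi$-family $T$ in $A_\infty$ such that $S_\xi^* T_\eta = 0$ in $B_\infty$ for all $\xi, \eta \in H$.
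\end{lemma}
\begin{proof}
Decompose $\pi$ into countably many cyclic representations. Let $\varphi$ be a convex combination, with non-zero weights, of the corresponding states, and let $(\pi_\varphi, H_\varphi, \xi_\varphi)$ be its GNS triple. Then $\pi$ is a subrepresentation of $\pi_\varphi \otimes 1$ on $H_\varphi \otimes \ell^2\Nz$.

We first recall the standard construction of isometries $v_n \in A$ with $v_n^* a v_n \to \varphi(a) 1$ for all $a \in A$. Since $A$ is simple and not of type I, $\varphi$ is a weak* limit of pure states \cite[11.2.4]{Dix}, and pure states can be excised \cite{AAP}. So for a finite set $F$ of contractions and $\ve > 0$, there is a positive element $e \in A$ of norm one with $\norm{e (a - \varphi(a)) e} < \ve$ for $a \in F$. By pure infiniteness, there is an isometry $v$ whose range projection lies in the hereditary subalgebra generated by $(e - (1 - \ve))_+$. Then $\norm{ev - v} \leq \ve$, so $\norm{v^* a v - \varphi(a)} < 5\ve$ for $a \in F$.

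Let $r_1, r_2, \dotsc \in A$ be isometries with mutually orthogonal ranges. Then $\pi(r_j^*) \to 0$ strongly. By separability, we can choose integers $j(n)$ so large that the isometries $t_{n,k} = v_n r_k r_{j(n)}$ satisfy
\begin{equation}
\label{strong}
  \lim_{n \to \infty} \norm{\pi(t_{n,k}^* a^*) \xi} = 0 \qquad (k \in \Nz, \ a \in A, \ \xi \in H).
\end{equation}
Let $t_k \in A_\infty$ be the class of $(t_{n,k})_n$. Then $t_k^* a t_l = \delta_{kl} \varphi(a) 1$. Hence $\pi_\varphi(a) \xi_\varphi \otimes \delta_k \mapsto a t_k$ extends to a $(\pi_\varphi \otimes 1)$-family in $A_\infty$. Let $T$ be its restriction to $H$. The element $S_\xi^* a t_{n,k}$ is the adjoint of $S_{\pi(t_{n,k}^* a^*) \xi}$, so \eqref{strong} shows that $S_\xi^* a t_k = 0$.
\end{proof}

\begin{theorem}
\label{THM:abs}
Let $A \subseteq B$ be a unital inclusion, where $A$ is separable, purely infinite and simple. Suppose that $B$ is generated by $A$ and a $\pi$-family, for some unital representation $\pi$ of $A$ on a separable Hilbert space. Then $B \cong A$.
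\end{theorem}
\begin{proof}
We use the following intertwining criterion \cite[Proposition~2.3.5]{Ror}. If $A \subseteq B$ are separable, and there are unitaries $u_n \in B$ such that $\norm{u_n a - a u_n} \to 0$ for all $a \in A$ and $\dist(u_n b u_n^*, A) \to 0$ for all $b \in B$, then $A \cong B$.

Let $S$ be the given family, and let $T$ be as in Lemma~\ref{LEM:exist}. Take a finite set $F \subseteq A$ of contractions, a finite set $\Xi \subseteq H$ of unit vectors and $\ve > 0$. Apply Proposition~\ref{PROP:conj} to the families $S$ and $T$ in $C = B_\infty$, and lift the resulting unitary to a sequence of unitaries in $B$. As $T_\xi \in A_\infty$, a sufficiently late term $u$ of this sequence satisfies $\norm{ua - au} < 2\ve$ for $a \in F$ and $\dist(u S_\xi u^*, A) < 2\ve$ for $\xi \in \Xi$.

By separability, we obtain unitaries $u_n \in B$ which asymptotically commute with $A$ and satisfy $\dist(u_n S_\xi u_n^*, A) \to 0$ for all $\xi \in H$. The elements $b \in B$ with $\dist(u_n b u_n^*, A) \to 0$ form a C*-algebra. It contains $A$ and all $S_\xi$, so it is $B$.
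\end{proof}

Let $s_1, s_2, \dotsc$ be the canonical generators of $\cO_\infty$. The vacuum state $\varphi_0$ is the state with $\varphi_0(s_i s_i^*) = 0$ for all $i$.

\begin{corollary}
\label{COR:free}
Let $A$ be a separable unital purely infinite simple C*-algebra and $\varphi$ a state on $A$. Then the reduced free product $(A,\varphi) * (\cO_\infty,\varphi_0)$ is isomorphic to $A$.
\end{corollary}
\begin{proof}
In the free product Hilbert space, the range of $s_j$ lies in the closed span of the words whose first letter comes from $\cO_\infty$. An element of $\ker \varphi$ maps these to words whose first letter comes from $A$, and those are annihilated by $s_i^*$. Thus $s_i^* a s_j = \delta_{ij} \varphi(a) 1$ for all $a \in A$. So $\pi_\varphi(a) \xi_\varphi \otimes \delta_i \mapsto a s_i$ extends to a $(\pi_\varphi \otimes 1)$-family, and Theorem~\ref{THM:abs} applies.
\end{proof}

\section{Cartan subalgebras in purely infinite groupoid C*-algebras}

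Let $\Sigma$ be a twist over a locally compact Hausdorff \'etale groupoid $G$ with unit space $X$, and assume that $A = C^*_r(G,\Sigma)$ is separable and simple. We refer to \cite{R08} for the construction of $A$. Let $E: \: A \to C_0(X)$ be the canonical conditional expectation.

Choose a lift to $\Sigma$ of every element of $G$. This identifies the space of the regular representation $\pi_y$ at $y \in X$ with $\ell^2(G_y)$, where $G_y$ is the set of arrows with source $y$. Call an operator on a space $\ell^2(\Omega)$ \emph{monomial} if its matrix has at most one non-zero entry in each row and each column. We need two standard facts.
\begin{itemize}
\item For $a \in A$, the diagonal part of the matrix of $\pi_y(a)$ is $\pi_y(E(a))$.
\item If $a \in C_c(G,\Sigma)$ is supported in a bisection, then every $\pi_y(a)$ is monomial. Such elements span a dense subspace of $A$.
\end{itemize}

Fix $x \in X$. The set $G_x$ is countable, because $\pi_x$ is a cyclic representation of a separable C*-algebra. Let $I = G_x \times \Nz$, and let $\pi = \pi_x \otimes 1$ on $H = \ell^2(I)$. Let $\cW$ be the set of finite words in the alphabet $I$, including the empty word $\emptyset$, and put
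$$
  \cH = \ell^2(\cW \times G) = \bigoplus_{n \geq 0} H^{\otimes n} \otimes \ell^2(G).
$$
We let $A$ act by $\bigoplus_{y \in X} \pi_y$ on the summand $n = 0$, and by $\pi$ in the first tensor factor on the other summands. In this way we view $A$ as a subalgebra of $\cL(\cH)$. The creation operators $S_\xi \zeta = \xi \otimes \zeta$ satisfy $a S_\xi = S_{\pi(a)\xi}$ and $S_\xi^* S_\eta = \spkl{\xi,\eta} 1$. For a word $\mu = i_1 \dotsm i_n$, write $S_\mu = S_{\delta_{i_1}} \dotsm S_{\delta_{i_n}}$, and let $S_\emptyset = 1$. The two relations show that
$$
  B = \overline{\rm span} \, \{ S_\mu a S_\nu^* : \mu, \nu \in \cW, \ a \in A \}
$$
is a C*-algebra. Let $(e_\lambda)$ be an approximate unit for $A$ contained in $C_0(X)$. Then $e_\lambda S_\xi \to S_\xi$ in norm. It follows that $(e_\lambda)$ is an approximate unit for $B$, and that $B$ is generated by $A$ and the elements $S_\xi a$.

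\begin{lemma}
\label{LEM:Cartan}
$D = B \cap \ell^\infty(\cW \times G)$ is a Cartan subalgebra of $B$.
\end{lemma}
\begin{proof}
$D$ is abelian and contains $(e_\lambda)$. Let $\Psi: \: \cL(\cH) \to \ell^\infty(\cW \times G)$ be the faithful conditional expectation onto the diagonal. Elements of $A$ preserve the length of words, and $\Psi(a) = E(a)$ for $a \in A$. Hence
$$
  \Psi(S_\mu a S_\nu^*) = \delta_{\mu\nu} \, S_\mu E(a) S_\mu^*.
$$
So $\Psi$ restricts to a faithful conditional expectation of $B$ onto $D$.

If $a$ is supported in a bisection, then $S_\mu a S_\nu^*$ is monomial. It therefore normalizes $\ell^\infty(\cW \times G)$, and hence $D$. So the normalizers of $D$ generate $B$.

It remains to show that every $b \in B$ which commutes with $D$ is diagonal. The projection $S_\mu S_\mu^*$ is the strong limit of $S_\mu e_\lambda S_\mu^* \in D$. So $b$ commutes with $S_\mu S_\mu^* - \sum_{i \in I} S_{\mu i} S_{\mu i}^*$, which is the projection onto $\delta_\mu \otimes \ell^2(G)$. In other words, $b = \bigoplus_{\mu \in \cW} b_\mu$ with $b_\mu \in \cL(\ell^2(G))$. For $f \in C_0(X)$, the element $(S_\mu f)^* b (S_\mu f)$ of $B$ is again of this block form, and its block at the empty word is $f^* b_\mu f$. Thus it suffices to show that $b_\emptyset$ is diagonal whenever $b \in B$ is of block form.

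For $c \in B$, let $c_\emptyset$ be the compression of $c$ to the summand $n = 0$. Compression annihilates $S_\mu a S_\nu^*$ unless $\mu = \nu = \emptyset$, so we may view $c_\emptyset$ as an element of $A$. Fix a unit vector $\zeta \in \ell^2(G)$. For $\gamma, \gamma' \in G_x$, we have
$$
  \lim_{n \to \infty} \spkl{\delta_{(\gamma',n)} \otimes \zeta, \, c \, (\delta_{(\gamma,n)} \otimes \zeta)} = \spkl{\delta_{\gamma'}, \pi_x(c_\emptyset) \delta_\gamma}.
$$
Indeed, it is enough to check this for $c = S_\mu a S_\nu^*$. It is clear if both words are empty. Otherwise the right hand side is zero, and the inner product on the left vanishes for all but at most one $n$.

If $c = b$ is of block form, the left hand side vanishes for $\gamma \neq \gamma'$. So $\pi_x(b_\emptyset)$ is diagonal, that is, $\pi_x(b_\emptyset) = \pi_x(E(b_\emptyset))$. Since $A$ is simple, $\pi_x$ is faithful. Hence $b_\emptyset = E(b_\emptyset)$, which is diagonal.
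\end{proof}

\begin{theorem}
\label{THM:Cartan}
For a separable purely infinite simple C*-algebra $A$, the following are equivalent:
\begin{enumerate}
\item[(i)] $A$ has a Cartan subalgebra;
\item[(ii)] $A \cong C^*_r(G,\Sigma)$ for a twist $\Sigma$ over a locally compact Hausdorff \'etale groupoid $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) implies (ii) by \cite[Theorem~5.9]{R08}. Assume (ii), and construct $B$ as above. By Lemma~\ref{LEM:Cartan}, we only have to show that $B \cong A$. If $A$ is unital, this is Theorem~\ref{THM:abs}.

If $A$ is not unital, then $A \cong A_0 \otimes \cK$ with $A_0$ unital, purely infinite and simple, by Zhang's theorem \cite[Proposition~4.1.3]{Ror}. Let $e_{jl} \in 1 \otimes \cK$ be the matrix units and $p = e_{11}$. The sums $\sum_{j \leq n} e_{jj}$ form an approximate unit for $B$, so $B \cong pBp \otimes \cK$. The algebra $B$ is generated by $A$ and the elements $S_\xi e_{ll}$, and $pBp$ is generated by the matrix entries of these generators. Since $e_{1j} S_\xi e_{l1} = S_{\pi(e_{1j})\xi} \, e_{l1}$, this means that $pBp$ is generated by $pAp \cong A_0$ and the elements $S_\xi e_{l1}$ with $\xi \in \pi(p)H$. The map $\xi \otimes \delta_l \mapsto S_\xi e_{l1}$ extends to a family in $pBp$ for the representation $\pi \otimes 1$ of $pAp$ on $\pi(p)H \otimes \ell^2\Nz$. Theorem~\ref{THM:abs} gives $pBp \cong A_0$, and thus $B \cong A$.
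\end{proof}

\begin{corollary}
\label{COR:tensor}
Let $A$ be a separable simple C*-algebra with a groupoid model, and let $A'$ be a UCT Kirchberg algebra. Then $A \otimes A'$ has a Cartan subalgebra. In particular, $C^*_r(\Gamma) \otimes \cO_\infty$ and $C^*_r(\Gamma) \otimes \cO_2$ have Cartan subalgebras for every countable C*-simple group $\Gamma$.
\end{corollary}
\begin{proof}
$A'$ has a groupoid model by \cite{Sp} and \cite[\S~5]{LR}. The product of the two models is a model for $A \otimes A'$. This algebra is simple and purely infinite (see \cite[\S~4.1]{Ror}), so Theorem~\ref{THM:Cartan} applies.
\end{proof}

\begin{remark}
For $r \geq 2$, the group $\Fz_r$ is C*-simple \cite{Pow}. So $C^*_r(\Fz_r) \otimes \cO_\infty$ has a Cartan subalgebra, while $C^*_r(\Fz_r)$ has none \cite[\S~4]{LR}. Both algebras are unital, simple, exact and non-nuclear, both have the completely bounded approximation property, and the unital inclusion of one into the other is a KK-equivalence. These data therefore cannot account for the absence of Cartan subalgebras in $C^*_r(\Fz_r)$.
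\end{remark}

\begin{question}
\label{Q:Z}
Does every separable simple $\cZ$-stable C*-algebra with a groupoid model have a Cartan subalgebra? Does $C^*_r(\Fz_r) \otimes \cZ$ have one?
\end{question}

\section{Cartan subalgebras in reduced C*-algebras of semisimple Lie groups}

Let $G$ be a connected linear semisimple Lie group. We use the following theorem of Wassermann \cite{Was}, a detailed proof of which is in \cite{CHST}. The algebra $C^*_r(G)$ is a countable direct sum of C*-algebras $A_j$, and $A_j$ is Morita equivalent to
$$
  C_0(V_j / W'_j) \rtimes R_j.
$$
Here $V_j$ is a finite dimensional real vector space, and $W_j = W'_j \rtimes R_j$ is a finite subgroup of $GL(V_j)$.

\begin{proposition}
\label{PROP:semisimple}
For every connected linear semisimple Lie group $G$, the algebra $C^*_r(G)$ has a Cartan subalgebra.
\end{proposition}
\begin{proof}
If $G$ is compact, $C^*_r(G)$ is a direct sum of matrix algebras. Otherwise $G$ is not amenable, so $C^*_r(G)$ has no non-zero finite dimensional representation. The Morita equivalence makes $A_j$ a $C_0(V_j/W_j)$-algebra whose fibres are Morita equivalent to finite dimensional C*-algebras. The fibres are therefore finite direct sums of copies of $\cK$. A separable $C_0(Y)$-algebra with stable fibres is stable if $Y$ is finite dimensional, locally compact and metrizable \cite{HRW}. So $A_j$ is stable, and \cite{BGR} gives
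$$
  A_j \cong (C_0(V_j / W'_j) \rtimes R_j) \otimes \cK.
$$
The vectors with trivial stabilizer in $W_j$ are dense in $V_j$. Hence $R_j$ acts topologically freely on $V_j / W'_j$, and $C_0(V_j / W'_j) \otimes c_0(\Nz)$ is a Cartan subalgebra of the right hand side. Now take the direct sum over $j$.
\end{proof}

For these algebras, the explanation asked for in \cite[\S~3]{LR} is thus that the tempered dual is described by finite groups acting faithfully on spaces of parameters.

\section{Non-existence of Cartan subalgebras in C*-algebras of solvable Lie groups}

Call an abelian subalgebra $D$ of a C*-algebra $Q$ \emph{regular} if it contains an approximate unit for $Q$ and its normalizers generate $Q$. Cartan subalgebras are regular, and so is $C_0(G^{(0)})$ in any groupoid model. The advantage of this weaker notion is that it passes to all quotients.

\subsection{Block decompositions}

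Let $D \subseteq Q$ be a regular abelian subalgebra. For a representation $\pi$ of $Q$ on $H$ and $x \in \Spec D$, let
$$
  H_x = \{ \xi \in H : \pi(d)\xi = d(x)\xi \text{ for all } d \in D \}
$$
be the eigenspace of $x$. Let $n$ be a normalizer. Then $n^*n \in D$, and $\pi(n)$ annihilates $H_x$ if $(n^*n)(x) = 0$. Otherwise $d \mapsto (n^*dn)(x) / (n^*n)(x)$ is a character $n.x$ of $D$ (see \cite{Kum86}), and $\pi(n)$ maps $H_x$ onto $H_{n.x}$ as $(n^*n)(x)^{1/2}$ times a unitary.

Given a finite self-adjoint set $F$ of normalizers and $0 < \ve < 1$, define a graph on $\Spec D$ by joining $x$ to $n.x$ whenever $n \in F$ and $(n^*n)(x) \geq \ve$. We refer to its connected components as \emph{$(F,\ve)$-components}. The sum of the eigenspaces $H_x$ over a component is called an \emph{$(F,\ve)$-block} of $\pi$.

Let $n_\ve = n f_\ve(n^*n)$, where $f_\ve: \: [0,\infty) \to [0,1]$ is continuous, vanishes on $[0,\ve]$ and equals $1$ on $[2\ve,\infty)$. Then $n_\ve \to n$ as $\ve \to 0$. If $H$ is the sum of its eigenspaces, then $\pi(n_\ve)$ is block diagonal for all $n \in F$. So every element of $Q$ can be approximated by elements which, for suitable $(F,\ve)$, are block diagonal in all such representations.

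\begin{lemma}
\label{LEM:blocks}
Let $J$ be an ideal of $Q$ with $Q/J \cong C_0(Y)$. Assume that every fibre of the restriction map $Y \to \Spec D$ is homeomorphic to a subset of $\Rz$. For $j \in \Nz$, let $\pi_j$ be a representation of $Q$, and let $x_j \in \Spec D$ have a non-zero eigenspace $H_j$ in $\pi_j$. If $\norm{\pi_j(b)|_{H_j}} \to 0$ for all $b \in J$, then for every $(F,\ve)$ there is $m \in \Nz$ such that the $(F,\ve)$-component of $x_j$ has at most $m$ elements for all large $j$.
\end{lemma}
\begin{proof}
Suppose not. Passing to a subsequence, we may assume that the component of $x_j$ has more than $j+1$ elements. Then all $x_j$ lie in the compact set on which $n^*n \geq \ve$ for some $n \in F$. Let $\omega$ be a free ultrafilter on $\Nz$ and $z = \lim_\omega x_j$. Let $\pi$ be the ultraproduct of the $\pi_j$, let $K_0$ be the ultraproduct of the spaces $H_j$, and let $K$ be the closed span of $\pi(Q) K_0$.

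The ideal $J$ acts as zero on $K$, so the image $C$ of $Q$ in $\cL(K)$ is commutative. An element $d \in D$ acts as the scalar $d(z)$ on $K_0$, and hence on $K$. So $\Spec C$ lies in the fibre over $z$. Moreover, a normalizer $n$ acts on $K$ either as zero or as $(n^*n)(z)^{1/2}$ times a unitary $u_n$. These unitaries form an abelian group $\cU$ with dense span in $C$. The space $u_n K_0$ is the ultraproduct of the eigenspaces of the points $n.x_j$. Therefore any two of the spaces $u K_0$, $u \in \cU$, are equal or orthogonal. Together they span $K$.

Let $\cU_0$ be the stabilizer of $K_0$, and let $\chi$ be a character of the discrete group $\cU / \cU_0$. The unitary which acts on $u K_0$ as the scalar $\chi(u)$ conjugates each $u \in \cU$ to $\chi(u) u$. So for a fixed $y \in \Spec C$, the map $u \mapsto \chi(u) y(u)$ extends to a character of $C$. This gives a continuous injection of the compact dual group of $\cU / \cU_0$ into $\Spec C$, and hence into $\Rz$. A compact interval with more than one point is not homogeneous, so the dual group is totally disconnected. Thus $\cU / \cU_0$ is a torsion group. In particular, the unitaries $u_n$ with $n \in F$ generate a subgroup of $\cU / \cU_0$ of some finite order $m$.

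For large $j$, there are $m+1$ distinct vertices within distance $m$ of $x_j$. For $\omega$-almost all $j$, they are reached from $x_j$ along the same $m+1$ words in $F$. If $n$ is the product of the letters of one of these words, then $(n^*n)(z) \geq \ve^m$, so none of its letters acts as zero on $K$. We obtain $m+1$ distinct translates of $K_0$ under our subgroup of order $m$, a contradiction.
\end{proof}

\subsection{Groups of exponential growth}

\begin{theorem}
\label{THM:solvable}
Let $G$ be a connected solvable Lie group of exponential growth. Then $C^*(G)$ has no regular abelian subalgebra. In particular, it has neither a Cartan subalgebra nor a groupoid model.
\end{theorem}
\begin{proof}
We first reduce to a small quotient, following \cite{AM}. By \cite{Gui,Jen}, exponential growth means that some operator ${\rm ad}\, Z$ on the Lie algebra of $G$ has an eigenvalue outside $i\Rz$. Let $\mathfrak s$ be a quotient Lie algebra of minimal dimension containing such an element $Z$, and let $V$ be a minimal ideal of $\mathfrak s$. By Lie's theorem, we may identify $V$ with $\Rz$ or $\Cz$ so that $\mathfrak s$ acts on it by scalars. By minimality of $\mathfrak s$, the eigenvalues of ${\rm ad}\, Z$ outside $i\Rz$ are exactly those on $V$. So the generalized eigenspaces for the eigenvalues in $i\Rz$ add up to a subalgebra $\mathfrak l$ with $\mathfrak s = V \rtimes \mathfrak l$. The centralizer of $V$ in $\mathfrak l$ is an ideal of $\mathfrak s$, hence zero by minimality.

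Thus $\mathfrak l$ is a real subspace of $\Cz$ which is not contained in $i\Rz$. The group $L = \exp(\mathfrak l)$ is closed in $\Cz^\times$, and either $L \cong \Rz$ or $L = \Cz^\times$. The adjoint action on $\mathfrak s$ maps $G$ onto $V \rtimes L$. So $C^*(G)$ has the quotient $C_0(\widehat V) \rtimes L$. Restricting to the closure of a non-zero orbit, we arrive at the quotient
$$
  Q = C_0(L \cup \{0\}) \rtimes L.
$$
This algebra acts faithfully on $H = L^2(L)$ and contains $\cK(H) = C_0(L) \rtimes L$. The quotient $Q / \cK(H)$ is $C_0(\widehat L)$, where $\widehat L$ is $\Rz$ or $\Rz \times \Zz$. In particular, $Q$ is not unital, and $\widehat L$ is homeomorphic to a subset of $\Rz$.

The unitization of $Q$ contains a Fredholm operator of non-zero index. Indeed, if $L \cong \Rz$, then $L \cup \{0\} \cong [0,\infty)$. So $K_*(Q) = 0$ by Connes' Thom isomorphism \cite{Con}, and the index map $K_1(C_0(\Rz)) \to \Zz$ is bijective. If $L = \Cz^\times$, then compressing $Q$ by the multiplier which averages over $\Tz$ gives the corresponding algebra for $L = (0,\infty)$.

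Now assume that $C^*(G)$, and hence $Q$, has a regular abelian subalgebra. Let $D \subseteq Q$ be one. For $d \in D$ and a normalizer $n$, the element $(nd - dn)(nd - dn)^*$ lies in $D \cap \cK(H)$. If this intersection were zero, $D$ would be central and so consist of scalars. This is impossible as $Q$ is not unital. Hence $D$ has a non-zero finite dimensional eigenspace. The sum of the finite dimensional eigenspaces is invariant under all normalizers, so it is $H$.

Every $(F,\ve)$-block is finite dimensional. Otherwise, one component would contain distinct points $x_1, x_2, \dotsc$ with non-zero eigenspaces. These are mutually orthogonal, so the restrictions of a compact operator to them tend to zero in norm. This contradicts Lemma~\ref{LEM:blocks} for $J = \cK(H)$.

Consequently, every element of the unitization of $Q$ is a norm limit of block diagonal operators with finite dimensional blocks. A Fredholm operator of this form has index zero. Since the index is locally constant, we have a contradiction.
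\end{proof}

For $L \cong \Rz$, the algebra $Q$ is the Wiener--Hopf algebra. It is an ideal of codimension one in the Toeplitz algebra, which does have Cartan subalgebras; these are studied in \cite{KS}.

\subsection{Nilpotent groups}

Among groups of polynomial growth, both answers occur.

\begin{remark}
The C*-algebra of the three-dimensional Heisenberg group has a Cartan subalgebra, namely the fixed point algebra $D$ of the action of $\Tz$ by rotations. Indeed, the Schr\"odinger representations are jointly faithful, and the image of each of them is $\cK$. In each of them, the rotations are implemented by a representation of $\Tz$ whose eigenspaces are the lines spanned by the Hermite functions. So an element lies in $D$ if and only if all its images are diagonal, and this happens if and only if it commutes with $D$. Averaging over $\Tz$ provides a faithful conditional expectation and an approximate unit in $D$, and the spectral subspaces consist of normalizers.
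\end{remark}

\begin{theorem}
\label{THM:nilpotent}
Let $G$ be the simply connected nilpotent Lie group whose Lie algebra has the basis $X, Y_1, Y_2, Z_1, Z_2$ and the non-zero brackets $[X,Y_i] = Z_i$. Then $C^*(G)$ has no Cartan subalgebra.
\end{theorem}
\begin{proof}
We have $A = C^*(G) \cong C_0(\Rz^2 \times \Rz^2) \rtimes \Rz$ for the action $r.(\lambda,y) = (\lambda, y + r\lambda)$. The characters of $A$ live over $\lambda = 0$ and form the space $\Rz^2 \times \widehat\Rz$. For a closed invariant set $\Omega$, let $I(\Omega)$ be the kernel of $A \to C_0(\Omega) \rtimes \Rz$. Suppose that $D$ is a Cartan subalgebra of $A$, with conditional expectation $E$.

We first show that two characters which agree on $D$ have the same coordinate $y$. A bounded continuous invariant function $f$ on $\Rz^2 \times \Rz^2$ is a central multiplier of $A$. As $D$ is maximal abelian, we have $fD \subseteq D$, and so $E(fa) = fE(a)$. Hence $E$ preserves $I(\Omega)$ whenever $\Omega$ is the zero set of such a function. This applies to $\{0\} \times \Rz^2$. Since $\det(\lambda,y)$ is invariant, it also applies to the orbits $\{\lambda\} \times \ell$, where $\lambda \neq 0$ and $\ell$ is an affine line parallel to $\lambda$. For such $\lambda$ and $\ell$, we have
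$$
  I(\{0\} \times \ell) = I(\{0\} \times \Rz^2) + \bigcap_{0 < t \leq 1} I(\{t\lambda\} \times \ell).
$$
So $E$ preserves $I(\{0\} \times \ell)$ for every line $\ell$. If two characters $\chi$, $\chi'$ have different coordinates $y$, $y'$, choose disjoint lines $\ell \ni y$ and $\ell' \ni y'$. The states $\chi \circ E$ and $\chi' \circ E$ vanish on $I(\{0\} \times \ell)$ and $I(\{0\} \times \ell')$, respectively, and these two ideals add up to $A$. Hence the states are different, which means that $\chi|_D \neq \chi'|_D$.

Now fix $\lambda$ and $\ell$ as above, and pass to the quotient $Q = C_0([0,1]\lambda \times \ell) \rtimes \Rz$. We keep the name $D$ for the image of $D$. For $0 < t \leq 1$, evaluation at $t\lambda$ gives a representation $\pi_t: \: Q \to \cK$. Evaluation at $0$ maps $Q$ onto $C_0(Y)$, where $Y = \ell \times \widehat\Rz$. Its kernel $J$ satisfies $\lim_{t \to 0} \norm{\pi_t(b)} = 0$ for $b \in J$. By the previous paragraph, every fibre of $Y \to \Spec D$ lies in a line. Since $\pi_t(D)$ is a non-degenerate abelian algebra of compact operators, the space of $\pi_t$ is a sum of finite dimensional eigenspaces.

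Fix $(F,\ve)$. By Lemma~\ref{LEM:blocks}, there is a bound on the number of eigenspaces in an $(F,\ve)$-block of $\pi_t$ which holds for all small $t$. Moreover, $n^*dn - dn^*n \in J$ for $d \in D$ and $n \in F$, so the variation of $d$ along the edges of these blocks tends to zero with $t$. Hence, as $t \to 0$, the distance of $\pi_t(d)$ to the scalars on each block tends to zero, uniformly over the blocks.

By \cite{Con}, the kernel of $\pi_t$ has trivial K-theory. So $K_0(Q) \cong \Zz$, and every $\pi_t$ maps a generator to $\pm 1 \in K_0(\cK)$. Write a generator as $[p] - [p_0]$, where $p$ is a projection in a matrix algebra over the unitization of $Q$ and $p_0$ is its scalar part. By approximation and functional calculus, we may assume that all $\pi_t(p)$ are block diagonal for some $(F_1,\ve_1)$. Choose finite self-adjoint sets of normalizers $F_1 \subseteq F_2 \subseteq \dotsb$ whose union has dense span in $Q$, and numbers $\ve_j$ decreasing to $0$. Then choose $t_j \to 0$ so quickly that the $(F_j,\ve_j)$-blocks of $\pi_{t_j}$ are finite dimensional, and that every $d \in D$ is asymptotically scalar on them.

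The class of $[\pi_{t_j}(p)] - [p_0]$ in $\Zz$ is the sum, over these blocks, of the differences of the ranks of $p$ and $p_0$. So there is a block $K_j$ on which the two ranks differ. Every element of $Q$ asymptotically commutes with the projections onto $K_j$. Compression therefore defines a $*$-homomorphism from $Q$ to the norm ultraproduct $\prod_\omega \cL(K_j)$. It annihilates $J$ and maps $D$ to scalars. So it is either zero or factors through $C(Y')$, where $Y'$ is a compact subset of a line in $Y$. On $Y$, the projection $p$ has the same constant rank as $p_0$, and vector bundles of constant rank over $Y'$ are trivial. In both cases, $p$ and $p_0$ become equivalent over the ultraproduct. Hence their ranks on $K_j$ agree for $\omega$-almost all $j$, a contradiction.
\end{proof}

\begin{question}
For which simply connected nilpotent Lie groups does the group C*-algebra have a Cartan subalgebra? Must such a group have nilpotency class at most two?
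\end{question}

\end{document}
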